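\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmma}[thm]{Lemma}
\newtheorem{ppsn}[thm]{Proposition}
\newtheorem{crlre}[thm]{Corollary}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{rmrk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tp}{\mathrm{top}}

\begin{document}

\title[Drinfeld--Jimbo deformation and twisting]{An Intrinsic Characterization of the
Compact Quantum Groups Obtained by Drinfeld--Jimbo Deformation and Twisting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact quantum group whose Hopf $*$-algebra is a finitely generated domain of
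finite Gelfand--Kirillov dimension, and whose maximal quantum subgroup of Kac type is a torus.
We prove that $G$ is the Drinfeld--Jimbo deformation of a compact connected Lie group, twisted
by a $2$-cochain on the weight lattice. No assumption is made on the fusion rules of $G$: the
highest weights, the root system and the deformation parameters are all constructed in the proof.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about quantum symmetry is which quantum groups can replace a compact Lie group
when a space is made noncommutative. On a compact connected Riemannian manifold nothing new
appears, since its quantum isometry group is the classical one~\cite{GJ18}. Two procedures are
known to turn a Lie group into a genuine quantum group of the same size. The first is twisting
by a dual unitary $2$-cocycle, which Goswami and Joardar~\cite{GJ14} showed to commute with the
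formation of quantum isometry groups. The second, to which they point at the end of their paper,
is the Drinfeld--Jimbo deformation $H\mapsto H_q$, for which Dirac operators were constructed
in~\cite{NT10}. One would like to know whether there is a third.

The classification results we know of assume a large part of Lie theory from the outset.
Woronowicz~\cite{W88} asked for the compact quantum groups with the fusion rules and dimensions
of $SU(n)$. The work of Kazhdan--Wenzl~\cite{KW} and Ohn~\cite{Ohn} concerns objects with such
prescribed fusion rules, and Neshveyev and Yamashita~\cite{NY16} settled Woronowicz's problem in
the non-Kac case. On the side of enveloping algebras, Rosso~\cite{Ro} and
Andruskiewitsch--Schneider~\cite{AS04} characterized quantized Borel algebras and their relatives
by growth. They start, however, from a Nichols algebra or a pointed Hopf algebra, so that
Chevalley-type generators are given in advance.

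Our aim is to start from the function algebra $\cO(G)$ of a compact quantum group, with neither
fusion rules nor generators prescribed. We assume that $\cO(G)$ is a finitely generated domain of
finite Gelfand--Kirillov dimension, as is the function algebra of a compact connected Lie group.
Finite Gelfand--Kirillov dimension is the same as polynomial growth of the dual~\cite{BV,DPR}.
We also assume that $G$ is as far from Kac type as $H_q$ is. The main result
(Theorem~\ref{main}) is the following.

\begin{main}
For a compact quantum group $G$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\cO(G)$ is a finitely generated domain of finite Gelfand--Kirillov dimension, and
the maximal quantum subgroup of Kac type of $G$ is a torus.
\item[(ii)] $G$ is isomorphic to $H_q^c$, the Drinfeld--Jimbo deformation of a compact connected
Lie group $H$, with one parameter in $(0,1)$ for each simple factor, twisted by a
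$\mathbb T$-valued $2$-cochain $c$ on the weight lattice whose coboundary descends to the dual
of the centre.
\end{enumerate}
\end{main}

Thus within this class there is no third procedure. If the centre of $H$ is connected, $c$ can
be taken to be a dual unitary $2$-cocycle. The deformation of~\cite{GJ14} then reduces every
spectral triple with such a symmetry to an $H_q$-equivariant one (Corollary~\ref{qiso}).

Let $\m$ be the ideal of functions vanishing on the torus. The main difficulty is to see that
$G$ has any infinitesimal structure at all; a priori one could have $\m=\m^2$. In
Section~\ref{s3} we show by an entropy estimate that irreducible representations are classified
by highest weights. In Section~\ref{s4} we show that conjugation by a suitable highest matrix
coefficient contracts $\m$, which gives $\bigcap_n\m^n=0$. In Section~\ref{s5} we identify
$\bigoplus_n\m^n/\m^{n+1}$ and recover the Chevalley generators. The entropy estimate is modelled
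on those for random walks on groups and fusion algebras~\cite{KV,HI}. That the Kac part should
govern large representations is suggested by the computation of Poisson boundaries
in~\cite{To,NY16}, although we do not use it. The use of growth to force a Cartan matrix and to
exclude primitive elements of higher degree comes from~\cite{Ro,AS04}.

We end this section with some notation. Representations are finite-dimensional and unitary, and
inner products are linear in the second variable. Tensor products of algebras are algebraic. The
circle group is $\mathbb T$. The letter $b$ denotes a positive constant which may change from
line to line.

\section{Compact quantum groups}\label{s2}

\subsection{Representations and the Haar state}

Our reference for this subsection is~\cite{NT}. Let $G$ be a compact quantum group with Hopf
$*$-algebra $A=\cO(G)$, antipode $S$ and Haar state $h$. A representation $W$ has matrix
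coefficients $u_{\xi\eta}\in A$, antilinear in $\xi\in W$ and linear in $\eta\in W$, and
$u_{\xi\otimes\xi',\eta\otimes\eta'}=u_{\xi\eta}u_{\xi'\eta'}$. The dual $*$-algebra
$\cU=A^*=\prod_XB(X)$, with $X$ running over the irreducibles, acts on $W$ by
$\langle\xi,\varphi\eta\rangle=\varphi(u_{\xi\eta})$. Its coproduct is denoted by $\hat\Delta$.

Let $\rho\in\cU$ be the Woronowicz character. It is positive and group-like,
$d(W)=\Tr_W\rho$ is the quantum dimension, and $S^2(u_{\xi\eta})=u_{\rho\xi,\rho^{-1}\eta}$. We
write $\rho(w)$ for the eigenvalue of an eigenvector $w$. Put $\|x\|_2=h(xx^*)^{1/2}$. Then
$\|xy\|_2\le\|x\|_2\|y\|$, where $\|y\|$ is the universal $C^*$-norm. Coefficients of
inequivalent irreducibles are orthogonal. If $X$ is irreducible and $(\zeta_i)$ is an orthonormal
eigenbasis for $\rho$, then
\begin{equation}\label{orth}
\Big\|\sum f_{ij}u_{\zeta_i\zeta_j}\Big\|_2^2=\frac1{d(X)}\sum|f_{ij}|^2\rho(\zeta_j).
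\end{equation}
Let $P$ be the projection onto a subrepresentation $Y\subset X\otimes W$, with $X$ irreducible.
The partial trace of $P(1\otimes\rho)$ over $W$ is an intertwiner of $X$, hence a scalar. So for
\emph{every} unit vector $\zeta\in X$,
\begin{equation}\label{ptr}
\sum_w\rho(w)\|P(\zeta\otimes w)\|^2=\frac{d(Y)}{d(X)},
\end{equation}
where $w$ runs over an orthonormal eigenbasis of $W$.

\begin{lmma}\label{est}
Let $X$ be irreducible, and decompose $X\otimes W$ into irreducibles by isometric intertwiners
$J\colon Y\to X\otimes W$. There are at most $d(W)^2$ of them. Let $X_0\subset X$ be a
$\rho$-invariant subspace. For a unit eigenvector $w\in W$ define $J_w\colon X_0\to Y$ by
$J_w\zeta=J^*(\zeta\otimes w)$. If $s=\sum f_{ij}u_{\zeta_i\zeta_j}$ with $\zeta_i\in X_0$, then
$su_{ww'}=\sum_Js_J$, where
\[
s_J=\sum f_{ij}u_{J_w\zeta_i,J_{w'}\zeta_j},\qquad
\|s_J\|_2\le d(W)\,\|J_w\|\,\|J_{w'}\|\,\|s\|_2 .
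\]
\end{lmma}

\begin{proof}
Since $X\subset Y\otimes\bar W$, we have $d(Y)\ge d(X)/d(W)$. This bounds the number of
summands. The estimate follows from \eqref{orth}, because $\rho J_{w'}=\rho(w')J_{w'}\rho$ and
$\rho(w')\le d(W)$.
\end{proof}

\subsection{The maximal quantum subgroup of Kac type}

Call $u_{\xi\eta}$ \emph{off-diagonal} if $\xi,\eta$ are eigenvectors of $\rho$ with different
eigenvalues. Let $\m$ be the ideal generated by the off-diagonal coefficients, that is, by the
range of $S^2-\mathrm{id}$. It is a Hopf $*$-ideal, and $A/\m$ is the algebra of the maximal
quantum subgroup of Kac type (see~\cite{So,To}).

If $x,y$ are eigenvectors of $S^2$ and $S^2y\ne y$, then $x$ or $xy$ is not fixed by $S^2$.
Hence
\begin{equation}\label{right}
\m=\sum_{y\text{ off-diagonal}}yA .
\end{equation}
If $A$ is generated by the coefficients of one representation, then the finitely many
off-diagonal entries of that representation generate $\m$ as an ideal.

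In Sections \ref{s3}--\ref{s5} we make the following assumptions.
\begin{enumerate}
\item[(A1)] $A$ is finitely generated and has no zero divisors.
\item[(A2)] $A$ has finite Gelfand--Kirillov dimension. In particular, for each $W$ the
dimensions of the irreducible summands of $W^{\otimes n}$ are bounded by a polynomial in $n$.
\item[(A3)] $A/\m=\cO(T)$ for a torus $T$.
\end{enumerate}
We write $\Gamma=\hat T$ additively, and $z^\gamma$, $\gamma\in\Gamma$, for the basis of
$\cO(T)=\C\Gamma$. Every representation is an orthogonal sum of weight spaces. The character
$\rho$ vanishes on $\m$, so it acts on vectors of weight $\mu$ by $e^{\ell(\mu)}$ for a
homomorphism $\ell\colon\Gamma\to\mathbb R$. If $\xi,\eta$ have weights $\mu,\nu$, we say that
$u_{\xi\eta}$ has \emph{biweight} $(\mu,\nu)$ and \emph{degree} $\mu-\nu$. These are algebra
gradings of $A$. Moreover $u_{\xi\eta}\equiv\langle\xi,\eta\rangle z^\mu$ modulo $\m$.

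\subsection{Drinfeld--Jimbo deformations and their twists}\label{DJ}

Let $H$ be a compact connected Lie group with maximal torus $T$, weight lattice $\Gamma$, simple
roots $\alpha_i$, root lattice $Q$ and Cartan matrix
$a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. Let $q_i\in(0,1)$ satisfy
$q_i^{a_{ij}}=q_j^{a_{ji}}$; this amounts to one parameter for each simple factor. Consider
finite-dimensional $\Gamma$-graded Hilbert spaces with operators $E_i$ of degree $\alpha_i$ such
that
\begin{equation}\label{chev}
E_iE_j^*-q_i^{-a_{ij}}E_j^*E_i=\delta_{ij}\frac{1-K_i^2}{q_i^{-1}-q_i},
\end{equation}
where $K_i$ acts in degree $\mu$ by $q_i^{\langle\mu,\alpha_i^\vee\rangle}$. With
$F_i=E_i^*K_i^{-1}$ these are the usual Chevalley relations.

An irreducible module of this kind is generated under the $E_i^*$ by a vector killed by all the
$E_i$. The weight $\lambda$ of this vector is dominant, and \eqref{chev} determines all inner
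products. So the module is the standard module $L(\lambda)$, which has the classical character.
The dual of $H_q$ is $\prod_\lambda B(L(\lambda))$, with the coproduct given by
$\hat\Delta_q(t)=t\otimes t$ for $t\in T$ and
$\hat\Delta_q(E_i)=E_i\otimes1+K_i\otimes E_i$; see \cite[Section~2.4]{NT}.

Let $c\colon\Gamma\times\Gamma\to\mathbb T$ be a normalized $2$-cochain whose coboundary
$\partial c$ factors through $(\Gamma/Q)^3$. Then $c\hat\Delta_q(\cdot)c^{-1}$ is coassociative
and defines a compact quantum group $H_q^c$~\cite{NY15,NY16}. When $\partial c=1$, this is the
twist of $H_q$ by a dual unitary $2$-cocycle on $T$. The following is essentially well known.

\begin{ppsn}\label{conv}
$H_q^c$ satisfies {\rm(A1)--(A3)}.
\end{ppsn}

\begin{proof}
The algebra $\cO(H_q)$ embeds in a tensor product of quantized Borel algebras and a Laurent
polynomial ring. This is an iterated skew polynomial and skew Laurent extension, hence a domain
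(cf.~\cite[Chapter~9]{Jo}). The algebra $\cO(H_q)$ has the same growth as $\cO(H)$, and its
maximal Kac subgroup is $T$ (cf.~\cite{To}). Twisting by $c$ does not change $\rho$, and it
multiplies products of bihomogeneous elements by nonzero scalars. As $\Gamma\times\Gamma$ can be
totally ordered, none of the three properties is affected.
\end{proof}

\section{Highest weights}\label{s3}

For a representation $X$, let $\ell(X)$ be the largest eigenvalue of $\log\rho$ and let $X^\tp$
be the corresponding eigenspace. Let $\cT_X$ be the span of the $u_{\xi\eta}$ with
$\xi,\eta\in X^\tp$.

\subsection{An entropy estimate}

Let $\mathbf L\in\cU$ be the central element acting on each irreducible $Y$ by $\ell(Y)$. Thus
$\mathbf L\ge\log\rho$. For $X$ irreducible, $W$ arbitrary and a unit vector $\zeta\in X^\tp$,
put
\begin{equation}\label{defect}
\delta_W(X)=\sum_w\rho(w)\big\langle\zeta\otimes w,(\mathbf L-\log\rho)(\zeta\otimes w)\big\rangle\ \ge0 .
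\end{equation}
By \eqref{ptr} this does not depend on $\zeta$. More precisely,
\begin{equation}\label{drift}
\frac{\delta_W(X)}{d(W)}=\sum_Y\frac{d(Y)}{d(X)d(W)}\,\ell(Y)-\ell(X)-\theta,
\qquad\theta=\frac{\Tr_W(\rho\log\rho)}{d(W)},
\end{equation}
where $Y$ runs over the irreducible summands of $X\otimes W$, with multiplicity. Note that
$\delta_{W\oplus W'}=\delta_W+\delta_{W'}$.

\begin{lmma}\label{entropy}
For every $W$ we have $\inf_X\delta_W(X)=0$.
\end{lmma}

\begin{proof}
Let $\mathbb E_n$ be the average over the irreducible summands $X$ of $W^{\otimes n}$, with
weights $d(X)/d(W)^n$. By \eqref{drift},
\[
\frac1{d(W)}\sum_{k<n}\mathbb E_k\,\delta_W=\mathbb E_n\,\ell-n\theta .
\]
Since $\rho$ is group-like, $n\theta$ is the $\mathbb E_n$-average of
$\Tr_X(\rho\log\rho)/d(X)$. This quantity is $\log d(X)$ minus the entropy of the density matrix
$\rho/d(X)$, so it is at least $\ell(X)-\log\dim X$. Hence the right-hand side is at most
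$\mathbb E_n\log\dim X$, which is $O(\log n)$ by (A2).
\end{proof}

\begin{lmma}\label{small}
For every $x\in\m$ there are $W$ and $b$ such that
\[
\|sx\|_2\le b\,\delta_W(X)^{1/2}\|s\|_2
\]
for all irreducible $X$ and all $s\in\cT_X$.
\end{lmma}

\begin{proof}
By \eqref{right} we may assume that $x=u_{ww'}$, where $w,w'\in W$ are unit eigenvectors with
$\rho(w)\neq\rho(w')$. Apply Lemma~\ref{est} with $X_0=X^\tp$. Say $\rho(w)<\rho(w')$; the other
case is symmetric. If $J_{w'}\ne0$, then $\ell(Y)\ge\ell(X)+\log\rho(w')$. Since
\eqref{defect} holds for every unit vector of $X^\tp$, it gives
\[
\rho(w)\big(\log\rho(w')-\log\rho(w)\big)\|J_w\|^2\le\delta_W(X).
\]
As $\|J_{w'}\|\le1$, the lemma follows.
\end{proof}

\subsection{Classification of the irreducible representations}

\begin{ppsn}\label{hw}
If $X$ is irreducible, then $X^\tp$ is one-dimensional, and its weight determines $X$ up to
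equivalence.
\end{ppsn}

\begin{proof}
Let $W$ be any representation and let $(w_k)$ be an orthonormal basis of weight vectors of
$W^\tp$. For each weight $\gamma$ of $W^\tp$ choose one $w_k$ of that weight, and put
$a_\gamma=u_{w_kw_k}$. We claim that there is an irreducible $X$ such that
\begin{equation}\label{span}
\cT_X\cT_W=\sum_\gamma\cT_Xa_\gamma .
\end{equation}

For any irreducible $X$, the space $\cT_X\cT_W=\cT_{X\otimes W}$ is the orthogonal sum of the
$\cT_Y$, over the inequivalent summands $Y$ of $X\otimes W$ with $\ell(Y)=\ell(X)+\ell(W)$. Fix
one copy of each such $Y$. An element $r\in\cT_X\cT_W$ is then given by a matrix $f$ on
$X^\tp\otimes W^\tp$ which is block diagonal and supported on these copies. Expanding $f$ in a
product basis gives $r=\sum s_{kl}u_{w_kw_l}$ with $s_{kl}\in\cT_X$. By \eqref{orth} and
$d(Y)\le d(X)d(W)$,
\[
\sum_{k,l}\|s_{kl}\|_2^2=\frac{e^{\ell(X)}}{d(X)}\|f\|_{\mathrm{HS}}^2
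\le d(W)e^{-\ell(W)}\|r\|_2^2 .
\]
Each $u_{w_kw_l}$ is congruent modulo $\m$ to $0$ or to some $a_\gamma$. By
Lemmas~\ref{entropy} and~\ref{small} we can therefore choose $X$ so that every $r$ lies within
distance $\frac12\|r\|_2$ of $\sum_\gamma\cT_Xa_\gamma$. This proves \eqref{span}.

Suppose that $W$ is irreducible and that $w_k,w_l$ have different weights. Then
$t=u_{w_kw_l}$ is nonzero and has nonzero degree. Choose a homomorphism
$\phi\colon\Gamma\to\mathbb R$ with $\phi(\deg t)>0$, and a homogeneous $s\ne0$ in $\cT_X$ with
$\phi(\deg s)$ maximal. The $a_\gamma$ have degree $0$, so \eqref{span} forces $st=0$. This
contradicts (A1). Hence the top space of an irreducible has a single weight.

Now let $W=X_1\oplus X_2$, where $X_1,X_2$ are irreducible and have the same top weight
$\gamma$. Let $t\in\cT_W$. By \eqref{span} and (A1), the equation $st=s'a_\gamma$ defines a
linear map $s\mapsto s'$ of the finite-dimensional space $\cT_X$. An eigenvector $s$ satisfies
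$s(t-\beta a_\gamma)=0$ for some $\beta\in\C$, so $t=\beta a_\gamma$. Thus $\dim\cT_W=1$. This
means that $X_1\cong X_2$ and $\dim X_1^\tp=1$.
\end{proof}

We can now write the irreducibles as $V_\lambda$, where $\lambda$ is the top weight and runs over
a subset $\Lambda\subset\Gamma$. Let $v_\lambda\in V_\lambda^\tp$ be a unit vector and put
$a_\lambda=u_{v_\lambda v_\lambda}$. The vector $v_\lambda\otimes v_\nu$ spans the top space of
$V_\lambda\otimes V_\nu$, so it generates a copy of $V_{\lambda+\nu}$. Hence $\Lambda$ is a
monoid and $a_\lambda a_\nu=a_{\lambda+\nu}$.

The \emph{depth} of a vector of weight $\mu$ in $V_\lambda$ is $\ell(\lambda-\mu)$. It is
positive unless $\mu=\lambda$. Put
\[
C(\lambda)=e^{-\ell(\lambda)}d(V_\lambda)=\sum_\zeta e^{-\operatorname{depth}\zeta},
\]
where $\zeta$ runs over a weight basis. Then $1\le C(\lambda)\le\dim V_\lambda$ and
$C(\lambda+\nu)\le C(\lambda)C(\nu)$. The span of the vectors of depth at most $D$ has dimension
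at most $e^DC(\lambda)$.

\section{A contracting automorphism}\label{s4}

\subsection{Choice of a weight}

\begin{lmma}\label{omega}
There is $\omega\in\Lambda$ such that $\|a_\omega^mx\|_2\to0$ as $m\to\infty$, for every
$x\in\m$.
\end{lmma}

\begin{proof}
On $V_\nu\otimes Z$, for any $Z$, the operator $\mathbf L$ is at most
$\ell(\nu)+1\otimes\mathbf L$. Take $Z=V_\lambda\otimes W$ and use
$\zeta=v_\nu\otimes v_\lambda$ in \eqref{defect}. This gives
$\delta_W(V_{\nu+\lambda})\le\delta_W(V_\lambda)$.

Let $\omega$ be the sum of finitely many elements of $\Lambda$ which generate the group
$\Lambda-\Lambda$. For each $\lambda\in\Lambda$ we have $m\omega-\lambda\in\Lambda$ when $m$ is
large. By Lemma~\ref{entropy}, $\delta_W(V_{m\omega})\to0$ for every $W$. Now apply
Lemma~\ref{small} with $s=a_{m\omega}$, noting that $\|a_{m\omega}\|_2\le1$.
\end{proof}

For the rest of this section fix such an $\omega$, and put $a=a_\omega$ and $W=V_\omega$. Let
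$w_0=v_\omega,w_1,\dots,w_p$ be an orthonormal weight basis of $W$, with depths $\epsilon_k$.
Choose $\epsilon>0$ with $\epsilon_k\ge\epsilon$ for $k\ge1$. For $\lambda\in\Lambda$, let $P$
be the projection of $V_\lambda\otimes W$ onto $V_{\lambda+\omega}$. By \eqref{ptr},
\begin{equation}\label{ratio}
\sum_{k=0}^pe^{-\epsilon_k}\|P(\zeta\otimes w_k)\|^2=\frac{C(\lambda+\omega)}{C(\lambda)}
=:1+\vartheta(\lambda)
\end{equation}
for every unit vector $\zeta\in V_\lambda$. Taking $\zeta=v_\lambda$ shows that
$\vartheta(\lambda)\ge0$.

\subsection{Vectors of bounded depth}

\begin{lmma}\label{bounded}
The sequence $C(m\omega)$ is bounded. Consequently, for every $\lambda\in\Lambda$, the sequence
$C(\lambda+m\omega)$ is bounded and $\sum_m\vartheta(\lambda+m\omega)<\infty$.
\end{lmma}

\begin{proof}
By (A2), $C(m\omega)$ grows at most polynomially, so $\inf_{m\geq1}\vartheta(m\omega)=0$. Apply
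\eqref{ratio} to $v=v_{n\omega}$ for a suitable $n\geq1$. We get
$\sum_{k\ge1}\|P(v\otimes w_k)\|^2<1$. So $1-P$ is injective on the span of the $v\otimes w_k$,
$k\ge1$, and hence $\ker P$ projects onto this span. Thus for each $k\ge1$ there is a weight
vector
\[
\psi=v\otimes w_k+\sum_j\zeta_j\otimes w_j\in\ker P,\qquad\zeta_j\perp v .
\]

Put $y_k=u_{w_kw_0}$, so that $y_0=a$, and give $y_k$ the depth $\epsilon_k$. We have
$u_{\psi,v\otimes w_0}=0$ and $V_{n\omega}\subset W^{\otimes n}$. So $a^ny_k$ is a linear
combination of monomials $y_{k_1}\cdots y_{k_{n+1}}$ of the same total depth, in which the first
$n$ letters are not all equal to $a$.

Applying this rule inside a monomial $y_{k_1}\cdots y_{k_m}$ strictly decreases
$\sum_jj\epsilon_{k_j}$, so the rewriting terminates. Hence every monomial is a combination of
monomials of the same length and depth which contain no subword $a^ny_k$ with $k\ge1$. If the
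depth is at most $D$, such a monomial has at most $D/\epsilon$ letters other than $a$, and they
all occur in the first $nD/\epsilon$ places.

The monomials of length $m$ span the space of coefficients $u_{\xi,v_{m\omega}}$,
$\xi\in V_{m\omega}$, compatibly with depth. Therefore the span of the vectors of depth at most
$D$ in $V_{m\omega}$ has dimension at most $\max\{\dim V_{j\omega}:j\le nD/\epsilon\}$. This is
bounded by a polynomial in $D$, independently of $m$. So $C(m\omega)$ is bounded. The last
assertion follows from $C(\lambda+m\omega)\le C(\lambda)C(m\omega)$.
\end{proof}

\begin{lmma}\label{near}
Given $D$ and $C_0$, there is $b$ with the following property. If $C(\lambda)\le C_0$ and
$\zeta\in V_\lambda$ lies in the span of the vectors of depth at most $D$, then
\[
\|(1-P)(\zeta\otimes w_0)\|^2\le b\,\vartheta(\lambda)\|\zeta\|^2 .
\]
\end{lmma}

\begin{proof}
Let $\zeta$ run over the vectors of depth at most $D$ in an orthonormal weight basis of
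$V_\lambda$, and let $N(D)\le e^DC_0$ be their number. Put
\[
\kappa(D)=\sum_\zeta\|(1-P)(\zeta\otimes w_0)\|^2,\qquad
\sigma(D)=\sum_\zeta\sum_{k\ge1}\|P(\zeta\otimes w_k)\|^2 .
\]
Summing \eqref{ratio} over $\zeta$ gives
\[
e^{-\max\epsilon_k}\sigma(D)\le\kappa(D)+\vartheta(\lambda)N(D).
\]

Let $N'(D)$ be the analogue of $N(D)$ for $V_{\lambda+\omega}$. It is the trace of $P$ on the
part of $V_\lambda\otimes W$ of total depth at most $D$. Hence
\[
N'(D)\le N(D)-\kappa(D)+\sigma(D-\epsilon).
\]
On the other hand, the map $\zeta\mapsto P(\zeta\otimes w_0)$ preserves depth. It is injective,
because $u_{P(\zeta\otimes w_0),v_{\lambda+\omega}}=u_{\zeta v_\lambda}a$ is nonzero for
$\zeta\neq0$ by (A1). So $N'(D)\ge N(D)$, and therefore $\kappa(D)\le\sigma(D-\epsilon)$.

Since $\sigma$ vanishes at negative arguments, induction on $\lfloor D/\epsilon\rfloor$ gives
$\kappa(D)\le b\,\vartheta(\lambda)$. Finally, $\kappa(D)$ is the squared Hilbert--Schmidt norm
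of the operator to be estimated.
\end{proof}

\subsection{Conjugation by the highest matrix coefficient}

A domain of finite Gelfand--Kirillov dimension is an Ore domain \cite[Chapter~4]{KL}. So $A$
embeds in a skew field $\mathbb D$. Let $\tau$ be the automorphism $x\mapsto axa^{-1}$ of
$\mathbb D$.

\begin{ppsn}\label{contr}
For $x\in A$, the space $\cS(x)$ spanned by the $\tau^j(x)$, $j\ge0$, is finite-dimensional. The
spectral radius of $\tau$ on $\cS(x)$ is at most $1$, and it is less than $1$ if $x\in\m$.
\end{ppsn}

\begin{proof}
Let $x$ be a coefficient of a representation $Z$. For $0\le j\le m$, the element
$\tau^j(x)a^m=a^jxa^{m-j}$ is a coefficient of $W^{\otimes j}\otimes Z\otimes W^{\otimes(m-j)}$.
It is taken between vectors whose weights lie in $m\omega$ plus the set of weights of $Z$.

Suppose that $V_\lambda$ contributes to this coefficient. Then $\lambda$ is a weight of the
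tensor product, and $\ell(\lambda-m\omega)$ is bounded below independently of $j$ and $m$. Since
$\epsilon_k\ge\epsilon$ for $k\ge1$, the difference $\lambda-m\omega$ belongs to a finite set
$F$ independent of $j$ and $m$. We may assume that $F+m\omega\subset\Lambda$ for large $m$.

So there is $D$ such that $a^jxa^{m-j}$ lies in the space $\cS_m$ spanned by the coefficients of
the $V_{\mu+m\omega}$, $\mu\in F$, between vectors of depth at most $D$. By
Lemma~\ref{bounded}, $\dim\cS_m$ is bounded. Hence $\cS(x)$ is finite-dimensional, and
$\cS(x)a^m\subset\cS_m$ for large $m$.

Put $\vartheta_m=\sum_{\mu\in F}\vartheta(\mu+m\omega)$. We claim that for large $m$
\begin{equation}\label{lower}
\|ra\|_2\ge(1-b\vartheta_m)\|r\|_2,\qquad r\in\cS_m,
\end{equation}
with $b$ independent of $m$. Write $r=\sum_\mu r_\mu$, where $r_\mu$ is a coefficient of
$V_{\mu+m\omega}$. Decompose $r_\mu a=r_\mu'+r_\mu''$ as in Lemma~\ref{est}, where $r_\mu'$ is
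the contribution of the summand $V_{\mu+(m+1)\omega}$.
\begin{itemize}
\item For every other summand, Lemma~\ref{near} gives $\|J_{w_0}\|^2\le b\vartheta_m$. So
$\|r_\mu''\|_2\le b\vartheta_m\|r_\mu\|_2$.
\item The map $\zeta\mapsto P(\zeta\otimes w_0)$ preserves depth, and by Lemma~\ref{near} it is
bounded below by $(1-b\vartheta_m)^{1/2}$ on the vectors concerned. By \eqref{orth},
$\|r_\mu'\|_2\ge(1-b\vartheta_m)(1+\vartheta_m)^{-1/2}\|r_\mu\|_2$.
\end{itemize}
The $r_\mu$ are mutually orthogonal, and so are the $r_\mu'$. This proves \eqref{lower}.

Since $\|a\|\le1$, the limit $|s|=\lim_m\|sa^m\|_2$ exists for $s\in\cS(x)$ and is a decreasing
limit. It is a norm on $\cS(x)$, by \eqref{lower}, (A1) and $\sum_m\vartheta_m<\infty$. Now
\[
|\tau^j(x)|\le\|\tau^j(x)a^j\|_2=\|a^jx\|_2 .
\]
The right-hand side is at most $\|x\|$, and by Lemma~\ref{omega} it tends to $0$ if $x\in\m$. As
$x$ is a cyclic vector for $\tau$ on $\cS(x)$, the proposition follows.
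\end{proof}

\begin{thm}\label{sep}
$\bigcap_n\m^n=0$.
\end{thm}

\begin{proof}
For $r>0$ let $\mathbb D_r$ be the sum of the generalized eigenspaces of $\tau$ in $\mathbb D$
with eigenvalues of modulus at most $r$. Then
$\mathbb D_r\mathbb D_{r'}\subset\mathbb D_{rr'}$. Since $\tau$ is injective,
$\bigcap_r\mathbb D_r=0$. By Proposition~\ref{contr}, $A\subset\mathbb D_1$, and the finitely
many generators of the ideal $\m$ lie in $\mathbb D_r$ for some $r<1$. Hence
$\m^n\subset\mathbb D_{r^n}$.
\end{proof}

\section{Recovering the deformation}\label{s5}

\subsection{The associated graded Hopf algebra}

We use the basic theory of braided Hopf algebras as presented in~\cite{AS02}. The algebra
$\gr A=\bigoplus_n\m^n/\m^{n+1}$ is a graded Hopf $*$-algebra with $\C\Gamma$ as its part of
order zero. It has finite Gelfand--Kirillov dimension, since monomials which are independent in
$\gr A$ lift to independent monomials in $A$.

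We have $\gr A=\cN\#\C\Gamma$, where $\cN=\bigoplus_n\cN^n$ is spanned by the elements of
biweight $(\alpha,0)$, $\alpha\in\Gamma$. This $\cN$ is a braided Hopf algebra generated by the
space $M=\cN^1$ of primitive elements of order one. The braiding is
\[
x\otimes x'\longmapsto z^\alpha x'z^{-\alpha}\otimes x\qquad(\deg x=\alpha).
\]

We need the following result of Rosso~\cite{Ro}; see also \cite[Section~2]{AS04}. \emph{Let
$x_1,x_2$ be a basis of a vector space with braiding
$x_i\otimes x_j\mapsto p_{ij}x_j\otimes x_i$, where $p_{11}$ is not a root of unity. If its
Nichols algebra has finite Gelfand--Kirillov dimension, then}
\begin{equation}\label{rosso}
p_{12}p_{21}=p_{11}^{-n}\quad\text{\emph{for some integer} }n\ge0 .
\end{equation}
The reason is that otherwise all the elements $(\operatorname{ad}x_1)^n(x_2)$ are nonzero, and
their ordered products force superpolynomial growth.

This applies to any two linearly independent primitive elements of $\cN$ on whose span the
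braiding is diagonal. Indeed, filter the subalgebra they generate by word length. The associated
graded algebra maps onto the Nichols algebra of their span, which therefore has finite
Gelfand--Kirillov dimension.

\begin{lmma}\label{M}
The space $M$ has a finite basis $(x_i,x_i^*)_{i\in I}$, with pairwise distinct degrees, and
with the following properties. The element $x_i$ has degree $\alpha_i$ with $\ell(\alpha_i)>0$,
and $z^\gamma x_iz^{-\gamma}=k_i(\gamma)x_i$ for a homomorphism $k_i\colon\Gamma\to\C^\times$.
There are $q_i\in(0,1)$ and integers $a_{ij}$, with $a_{ii}=2$ and $a_{ij}\le0$ for $i\ne j$,
such that
\begin{equation}\label{kij}
k_i(\alpha_i)=q_i^2,\qquad k_i(\alpha_j)=\overline{k_j(\alpha_i)},\qquad
|k_i(\alpha_j)|=q_i^{a_{ij}} .
\end{equation}
\end{lmma}

\begin{proof}
The ideal $\m$ is generated by finitely many off-diagonal coefficients. So only finitely many
homogeneous components $M_\alpha$ are nonzero, and for these $\ell(\alpha)\ne0$.

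For $x\in M_\alpha$, the coproduct of $\gr A$ is $\Delta x=x\otimes1+z^\alpha\otimes x$. Hence
$S^2x=z^{-\alpha}xz^\alpha$. But also $S^2x=e^{\ell(\alpha)}x$. So the braiding on $M_\alpha$ is
$e^{-\ell(\alpha)}$ times the flip. If $\dim M_\alpha\ge2$, then \eqref{rosso} fails. Thus each
nonzero $M_\alpha$ is a line, on which $\Gamma$ acts by a homomorphism to $\C^\times$. The
involution maps $M_\alpha$ onto $M_{-\alpha}$ and conjugates this homomorphism. This gives the
basis, with $q_i^2=e^{-\ell(\alpha_i)}$.

The element $x_j^*$ has self-braiding $q_j^{-2}$. Apply \eqref{rosso} to $x_i$ and $x_j^*$, in
both orders. We get
\[
\overline{k_j(\alpha_i)}\,k_i(\alpha_j)^{-1}=q_i^{-2n}=q_j^{2n'},\qquad n,n'\ge0 .
\]
This number is both $\geq1$ and $\leq1$, so it equals $1$. Applying \eqref{rosso} to $x_i$ and
$x_j$, $i\neq j$, now gives $|k_i(\alpha_j)|^2=q_i^{2a_{ij}}$ with $a_{ij}\le0$.
\end{proof}

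\subsection{Chevalley generators and the root datum}

We regard homomorphisms $k\colon\Gamma\to\C^\times$ as group-like elements of $\cU$ which vanish
on $\m$. Write $k_i=\chi_iK_i$, with $K_i=|k_i|$ and $\chi_i\in T$. By \eqref{kij},
\begin{equation}\label{chi}
\chi_i(\alpha_i)=1,\qquad\chi_i(\alpha_j)\chi_j(\alpha_i)=1 .
\end{equation}

The space $\m/\m^2$ has no component of degree $0$. So the grading by degree identifies
$A/\m^2$ with $\C\Gamma\oplus M\cdot\C\Gamma$ as an algebra. Define $E_i\in\cU$ to vanish on
$\m^2$, to take the value $1$ on each $x_iz^\gamma$, and to vanish on the remaining basis
elements. Then $E_i$ raises weights by $\alpha_i$, and
\begin{equation}\label{cop}
\hat\Delta(E_i)=E_i\otimes1+k_i\otimes E_i,\qquad
\hat\Delta(E_i^*)=E_i^*\otimes1+\bar k_i\otimes E_i^* .
\end{equation}

Suppose that $\varphi\in\cU$ shifts weights by $\beta$ and satisfies
$\hat\Delta\varphi=\varphi\otimes1+k\otimes\varphi$, with $k$ as above. Then $\varphi$ vanishes
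on $\m^2$, and the following statements hold.
\begin{enumerate}
\item[(a)] If $\beta$ is neither $0$ nor one of the $\pm\alpha_i$, then $\varphi=0$.
\item[(b)] If $\beta=0$ and $k\ne1$, then $\varphi$ is a multiple of $1-k$. Indeed, $\varphi$
factors through $\C\Gamma$, and commutativity gives
$\varphi(z^\gamma)(1-k(\gamma'))=\varphi(z^{\gamma'})(1-k(\gamma))$.
\item[(c)] If $\beta=-\alpha_i$, then $\varphi$ is determined by its value on $x_i^*$, and takes
that value on every $x_i^*z^\gamma$. In particular $E_i^*(x_i^*)\neq0$.
\end{enumerate}

\begin{ppsn}\label{root}
There are homomorphisms $\alpha_i^\vee\colon\Gamma\to\mathbb Z$ with
$K_i(\mu)=q_i^{\langle\mu,\alpha_i^\vee\rangle}$. The triple
$(\Gamma,(\alpha_i),(\alpha_i^\vee))$ is the based root datum of a compact connected Lie group
$H$, with Cartan matrix $(a_{ij})$. After rescaling the $E_i$ we have
\begin{equation}\label{twchev}
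E_iE_j^*-k_i(\alpha_j)^{-1}E_j^*E_i=\delta_{ij}\frac{1-K_i^2}{q_i^{-1}-q_i}.
\end{equation}
\end{ppsn}

\begin{proof}
Let $\varphi_{ij}$ be the left-hand side of \eqref{twchev}. By \eqref{cop} and the middle
equality of \eqref{kij}, the mixed terms in its coproduct cancel, so that
\[
\hat\Delta\varphi_{ij}=\varphi_{ij}\otimes1+k_i\bar k_j\otimes\varphi_{ij}.
\]
By (b), $\varphi_{ii}=c_i(1-K_i^2)$ for a scalar $c_i$. With $F_i=E_i^*K_i^{-1}$ this reads
$[E_i,F_i]=c_i(K_i^{-1}-K_i)$. Multiply by $\log K_i$ and take the trace in a representation
where $E_i\ne0$:
\[
2\log q_i\cdot\Tr(E_iE_i^*K_i^{-1})=c_i\Tr\big((K_i^{-1}-K_i)\log K_i\big).
\]
The left-hand side is negative, and the trace on the right is nonpositive. So $c_i>0$, and we can
rescale $E_i$ to obtain \eqref{twchev} for $i=j$.

Thus every representation of $G$ is a $U_{q_i}(\mathfrak{sl}_2)$-module on which $K_i$ is
positive. Hence the eigenvalues of $K_i$ are integer powers of $q_i$. Every element of $\Gamma$
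is a weight of some representation, so this defines $\alpha_i^\vee$, and
$\langle\alpha_j,\alpha_i^\vee\rangle=a_{ij}$. Moreover, the set of weights of any representation
is invariant under the reflection $s_i(\mu)=\mu-\langle\mu,\alpha_i^\vee\rangle\alpha_i$.

The weights of a generating representation form a finite set which generates $\Gamma$. So the
$s_i$ generate a finite group. For an invariant inner product on $\Gamma\otimes\mathbb R$ we have
$\alpha_i^\vee=2(\alpha_i,\cdot)/(\alpha_i,\alpha_i)$, and hence $(\alpha_i,\alpha_j)\le0$ for
$i\ne j$. The $\alpha_i$ also lie in the open half-space $\ell>0$, so they are linearly
independent. It follows that $(a_{ij})$ is a Cartan matrix of finite type, and we have a based
root datum.

For $i\ne j$, linear independence shows that $\alpha_i-\alpha_j$ is neither $0$ nor of the form
$\pm\alpha_l$. So $\varphi_{ij}=0$ by (a).
\end{proof}

\begin{ppsn}\label{gen}
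The subalgebra of $\cU$ generated by $T$ and the $E_i,E_i^*$ separates the points of $A$.
\end{ppsn}

\begin{proof}
We first show that $\cN^n$ contains no nonzero primitive element for $n\ge2$. The space $\cN^n$
is spanned by monomials in the $x_j,x_j^*$, and its primitive elements form a graded
$\Gamma$-submodule. So if there is a nonzero primitive element $x'$, we can choose it to have the
same degree and the same $\Gamma$-eigenvalues as some monomial. Let this monomial contain $m_j$
letters $x_j$ and $m_j'$ letters $x_j^*$. Put $\beta=\sum m_j\alpha_j$ and
$\beta'=\sum m_j'\alpha_j$.

By \eqref{kij}, for the pair $(x_i,x')$ we have $p_{11}=q_i^2$ and
$p_{12}p_{21}=q_i^{2\langle\beta,\alpha_i^\vee\rangle}$. For the pair $(x_i^*,x')$ we have
$p_{11}=q_i^{-2}$ and $p_{12}p_{21}=q_i^{-2\langle\beta',\alpha_i^\vee\rangle}$. So \eqref{rosso}
gives $(\beta,\alpha_i)\le0$ and $(\beta',\alpha_i)\le0$ for all $i$. Hence
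$(\beta,\beta)\le0$ and $(\beta',\beta')\le0$. Then $\beta=\beta'=0$ and $n=0$, a contradiction.

Thus $\cN$ is the Nichols algebra of $M$. Equivalently, the iterated coproduct induces an
injection $\m^n/\m^{n+1}\to(\m/\m^2)^{\otimes n}$ for each $n\ge1$. The functionals $E_it$ and
$E_i^*t$, $t\in T$, vanish on $\m^2$ and separate the points of $\m/\m^2$, by (c). Therefore
their $n$-fold products vanish on $\m^{n+1}$ and separate the points of $\m^n/\m^{n+1}$. Also $T$
separates the points of $A/\m$. Theorem~\ref{sep} completes the proof.
\end{proof}

\subsection{The main theorem}

We can now put the pieces together.

\begin{thm}\label{main}
A compact quantum group satisfies {\rm(A1)--(A3)} if and only if it is isomorphic to $H_q^c$ for
some $H$, $q$ and $c$ as in Section~{\rm\ref{DJ}}. If the centre of $H$ is connected, then $c$
can be chosen to be a bicharacter.
\end{thm}

\begin{proof}
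One direction is Proposition~\ref{conv}. For the other, let $H$ be given by
Proposition~\ref{root}. By \eqref{kij} we have $q_i^{a_{ij}}=q_j^{a_{ji}}$.

We first remove the phases from \eqref{twchev}. Order $I$. The $\alpha_j$ are linearly
independent and $\mathbb T$ is divisible. So there are $\phi_i\in T$ with
$\phi_i(\alpha_j)=\chi_j(\alpha_i)$ for $j<i$ and $\phi_i(\alpha_j)=1$ for $j\ge i$. Put
$\psi_i=\chi_i\phi_i$. By \eqref{chi},
\begin{equation}\label{phi}
\phi_i(\alpha_j)=\psi_j(\alpha_i)\qquad\text{for all }i,j .
\end{equation}
Put $E_i'=E_i\phi_i$. Passing from $E$ to $E'$ multiplies the coefficient $k_i(\alpha_j)^{-1}$ in
\eqref{twchev} by $\phi_j(\alpha_i)\phi_i(\alpha_j)^{-1}=\chi_i(\alpha_j)$. Hence the $E_i'$
satisfy \eqref{chev}. Their coproduct is
\[
\hat\Delta(E_i')=E_i'\otimes\phi_i+\psi_iK_i\otimes E_i' .
\]

Next we construct $c$. Extend $\alpha_i\mapsto\phi_i$ and $\alpha_i\mapsto\psi_i$ to
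homomorphisms $\beta\mapsto\phi_\beta$ and $\beta\mapsto\psi_\beta$ from $Q$ to $T$. Choose
representatives $\mu_0$ for $\Gamma/Q$, with $0$ representing $Q$. For $\beta,\beta'\in Q$ put
\[
c(\mu_0+\beta,\nu_0+\beta')=\phi_\beta(\nu_0+\beta')\,\psi_{\beta'}(\mu_0).
\]
By \eqref{phi},
\[
c(\mu+\alpha_i,\nu)=\phi_i(\nu)c(\mu,\nu),\qquad c(\mu,\nu+\alpha_i)=\psi_i(\mu)c(\mu,\nu).
\]
These identities show that $\partial c$ is $Q$-invariant in each variable. They also show that
\[
\hat\Delta(E_i')=c\,(E_i'\otimes1+K_i\otimes E_i')\,c^{-1}.
\]
If the centre of $H$ is connected, then $\Gamma/Q$ is free. The representatives can then be
chosen to form a subgroup, and $c$ is a bicharacter.

By Proposition~\ref{gen}, the irreducible representations of $G$, with their gradings and the
operators $E_i'$, are irreducible and pairwise inequivalent modules for \eqref{chev}. So
$V_\lambda\cong L(\lambda)$ for $\lambda\in\Lambda$, and $\Lambda$ consists of dominant weights.
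The tensor product of representations of $G$ is the one given by $c\hat\Delta_q(\cdot)c^{-1}$.

It remains to see that every dominant weight occurs. A self-conjugate generating representation
of $G$ has the character of a self-dual representation of $H$ whose weights generate $\Gamma$.
That representation of $H$ is faithful, so its tensor powers contain every irreducible
representation of $H$. Tensor products decompose in the same way for $H$ and for $H_q^c$. Hence
$\Lambda$ is the set of all dominant weights, and $(\cU,\hat\Delta)$ is the dual of $H_q^c$.
\end{proof}

\begin{crlre}
Under {\rm(A1)--(A3)}, $G$ has the fusion rules and dimensions of a compact connected Lie group
$H$, and the Gelfand--Kirillov dimension of $\cO(G)$ is $\dim H$. If $T$ is a circle, then $G$ is
$\mathbb T$, or $SU_q(2)$ with $0<|q|<1$, or $SO_q(3)$ with $0<q<1$.
\end{crlre}

\begin{proof}
Only the last assertion needs comment. In rank one, $H$ is $\mathbb T$, $SU(2)$ or $SO(3)$, and
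$G$ is determined by $H$, $q_1$ and $\chi_1$. The condition $\chi_1(\alpha_1)=1$ forces
$\chi_1=1$ for $SO(3)$. For $SU(2)$ it allows $\chi_1=\pm1$, which gives $SU_{\pm q_1}(2)$.
\end{proof}

\subsection{Quantum isometry groups}

Let $(\mathcal A^\infty,\mathcal H,\mathcal D)$ be a spectral triple of compact type, and let $R$
be a positive invertible operator commuting with $\mathcal D$. Let $\mathbf Q'_R(\mathcal D)$ be
the category of compact quantum groups acting on it by orientation and $R$-twisted volume
preserving isometries. Its universal object is denoted by
$\widetilde{\mathrm{QISO}}{}^+_R(\mathcal D)$~\cite{BG}.

Let $\sigma$ be a dual unitary $2$-cocycle on an object $G$ of this category. Goswami and Joardar
construct a deformed triple $\mathcal D_\sigma$ and an operator $R^\sigma$. They prove that
$G^\sigma$ is an object of $\mathbf Q'_{R^\sigma}(\mathcal D_\sigma)$, and that
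$\widetilde{\mathrm{QISO}}{}^+_{R^\sigma}(\mathcal D_\sigma)\cong
\widetilde{\mathrm{QISO}}{}^+_R(\mathcal D)^\sigma$ \cite[Lemma~4.12, Theorem~4.16]{GJ14}. Our
theorem supplies a cocycle that undoes the twist.

\begin{crlre}\label{qiso}
Let $G$ be an object of $\mathbf Q'_R(\mathcal D)$ satisfying {\rm(A1)--(A3)}. Then
$G\cong H_q^c$. If the centre of $H$ is connected, there is a dual unitary $2$-cocycle $\sigma$
on $T$ such that $H_q$ is an object of $\mathbf Q'_{R^\sigma}(\mathcal D_\sigma)$. If moreover
$G$ is the universal object, then
$\widetilde{\mathrm{QISO}}{}^+_{R^\sigma}(\mathcal D_\sigma)\cong H_q$.
\end{crlre}

\begin{proof}
By Theorem~\ref{main} we may take $c$ to be a bicharacter. Apply the results just quoted with
$\sigma=c^{-1}$.
\end{proof}

\begin{rmrk}
Some condition on the Kac part is needed for the conclusion. The product of $SU_q(2)$ with the
dual of the integer Heisenberg group satisfies (A1) and (A2), but its fusion rules are not
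commutative. We have not treated general Kac parts. Such a treatment would include the
classification of all Kac type quantum groups satisfying (A1) and (A2).
\end{rmrk}

\begin{rmrk}
We do not know whether the absence of zero divisors follows from the other assumptions. It is
used in Proposition~\ref{hw}, in Lemma~\ref{near}, and in the construction and study of $\tau$.
In Sections~\ref{s3} and~\ref{s4}, subexponential growth would suffice in place of (A2).
Polynomial growth is needed only for \eqref{rosso}.
\end{rmrk}

\end{document}
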